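\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,scale={0.72,0.76}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pos}{\mathcal{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Lo}{\mathsf{L}}
\newcommand{\Up}{\mathsf{U}}
\newcommand{\Ai}{\mathcal{A}}
\newcommand{\Op}{O_{\prec}(1)}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Matrix Whittaker processes and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

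\begin{abstract}
Arista, Bisi and O'Connell showed that a polymer model with $d\times d$ inverse Wishart weights is governed by matrix Whittaker measures. We determine the edge asymptotics of these measures and of the associated Markov process. For every $d$, every admissible homogeneous parameter and every slope, the logarithms of the eigenvalues converge, after rescaling, to the Airy line ensemble. In particular, the $d$ eigenvalues of the partition function share one explicit free energy, and their logarithms fluctuate as the top $d$ points of the Airy point process. The proof rests on an exact decoupling, valid for inhomogeneous parameters as well: repeated planar duality of Gaussian fields turns a Whittaker array of dimension $d$ into independent Whittaker arrays of dimensions $1$ and $d-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Directed polymers are among the basic models of the Kardar--Parisi--Zhang universality class, and the log-gamma polymer~\cite{Sep12} is one of the few that can be solved exactly. Its fluctuations were analysed in two stages. First, the geometric Robinson--Schensted--Knuth (RSK) correspondence expressed its law through Whittaker measures~\cite{COSZ14,OSZ14}. This description then led to Tracy--Widom asymptotics~\cite{BCR13,BCD21} and to the convergence of the edge of the Whittaker process to the Airy line ensemble~\cite{DW21,AH26}.

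Following work of O'Connell~\cite{OC21} on matrix diffusions, Arista, Bisi and O'Connell~\cite{ABO23} carried out the first stage for a noncommutative version of the model. The present article carries out the second.

To define the model, let $W_{(i,j)}$, $i,j\geq1$, be independent $d\times d$ inverse Wishart matrices with parameters $\alpha_i+\beta_j>\frac{d-1}{2}$. Set $Z(1,1):=W_{(1,1)}$ and, at the other sites of the quadrant,
\begin{equation}\label{eq:polymer}
Z(i,j):=S^{1/2}\,W_{(i,j)}\,S^{1/2},\qquad S=Z(i-1,j)+Z(i,j-1),
\end{equation}
where $Z=0$ outside the quadrant. For $d=1$ these are the log-gamma partition functions. The main result of~\cite{ABO23} realises $Z(n,N)$, for $n\geq N$, as the first component of a Markov process
\[
Y(n)=(Y_1(n),\dots,Y_N(n))
\]
of positive definite matrices, called the \emph{bottom edge}, and identifies the law of $Y(n)$ as a \emph{matrix Whittaker measure}.

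Later, Krajenbrink and Le Doussal~\cite{KLD24} studied the weak noise regime and found an invariant measure. Barraquand and Ouyang~\cite{BO25} constructed stationary versions of the model on a quadrant and on a strip, and left the law of large numbers for $N^{-1}\log\det Z(N,N)$ as a conjecture. To our knowledge it has remained open for every $d\geq2$. One difficulty is that~\eqref{eq:polymer} is not linear in $S$, so that the usual subadditivity argument is unavailable.

Our first main result (Theorem~\ref{thm:decoupling}) is exact and holds for all parameters. We embed the bottom edge in a rectangular array of matrices and apply an explicit sequence of Gaussian resamplings, which does not involve $\alpha$ or $\beta$. The output is a pair of \emph{independent} arrays of the same type: a scalar one with parameters $\alpha_i+\beta_j-\frac{d-1}{2}$, and one of dimension $d-1$ with the original parameters.

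Our second main result (Theorem~\ref{thm:main}) concerns the homogeneous case $\alpha_i+\beta_j=\theta$. List the logarithms of the eigenvalues of $Y_1(n)$ in decreasing order, then those of $Y_2(n)$, and so on, and call the resulting sequence $\Lambda_1(n),\Lambda_2(n),\dots$. We prove that, for each fixed $k$, the curve $\Lambda_k$ agrees up to $o(N^{1/3})$ with the $k$-th line of the scalar array. Consequently, for every slope $r>0$ and with explicit constants,
\[
\left(\frac{\Lambda_k(rN+\kappa\tau N^{2/3})-Nf(r)-f'(r)\kappa\tau N^{2/3}}{\sigma N^{1/3}}\right)_{k\geq1,\,\tau\in\R}
\Longrightarrow\ \big(\Ai_k(\tau)-\tau^2\big)_{k\geq1,\,\tau\in\R},
\]
where $\Ai$ is the Airy line ensemble. Each matrix of the bottom edge thus carries $d$ consecutive Airy lines. The statistics are those of the Gaussian unitary ensemble, although the matrices are real.

For the polymer, this gives the joint fluctuations of all $d$ eigenvalues of $Z$. We also settle the law of large numbers (Corollary~\ref{coro:polymer}). On the diagonal it reads
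\[
\frac1N\log\det Z(N,N)\longrightarrow-2d\,\Psi\Big(\frac\theta2-\frac{d-1}{4}\Big)\qquad\text{a.s.\ and in }L^1,
\]
where $\Psi$ is the digamma function; our $\theta$ is $2\theta$ in~\cite{BO25}. The case $k=1$ of the limit theorem is elementary: by a classical property of inverse Wishart matrices, the $(1,1)$ entries in~\eqref{eq:polymer} form a scalar log-gamma polymer. The content of the theorem lies in the eigenvalues below the largest.

Several ideas come from earlier work. The construction of the array adapts to matrices the local moves of~\cite{OSZ14}, in the form used for Young diagrams in~\cite{NZ17,BOZ21}. Each resampling is an instance of the classical duality of planar electrical networks. The idea of iterating it was suggested by the transitions of Lapid and Mao~\cite{LM20} between the Shalika and Zelevinsky models of Speh representations, although our proofs use no representation theory. All asymptotic results for $d=1$ are taken from the literature.

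\subsubsection*{Organisation of the article}
In \S~\ref{sec:arrays} we construct the arrays and recover the bottom edge from them. In \S~\ref{sec:duality} we prove the decoupling, and in \S~\ref{sec:edge} we derive the edge asymptotics. That derivation needs a bound on the increments of the bottom edge, which is proved separately in \S~\ref{sec:regularity}. Appendix~\ref{app:scalar} collects the scalar results that we use.

\subsection{Notation and preliminary notions}

\subsubsection*{Matrices}
We write $\pos_d$ for the set of real positive definite $d\times d$ matrices. For $x\in\pos_d$, the determinant is $|x|$ and the eigenvalues are $\|x\|=\lambda_1(x)\geq\dots\geq\lambda_d(x)$. For a vector $w$ we put $x[w]:=w^\top xw$. Inequalities between matrices refer to quadratic forms. Note that $\tr[xy^{-1}]\leq c$ implies $x\leq cy$, and that
\begin{equation}\label{eq:detsum}
|x+y|=|x|\,|y|\,|x^{-1}+y^{-1}|.
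\end{equation}

\subsubsection*{Measures}
The measure $\mu_d(\diff x):=|x|^{-(d+1)/2}\prod_{i\leq j}\diff x_{ij}$ on $\pos_d$ is invariant under inversion and under $x\mapsto gxg^\top$ for invertible $g$. The inverse Wishart law with parameter $\theta>\frac{d-1}2$ is $\Gamma_d(\theta)^{-1}|x|^{-\theta}\e^{-\tr[x^{-1}]}\mu_d(\diff x)$. If $W$ has this law, then $\tr[W^{-1}]$ is a gamma variable of shape $d\theta$. The diagonal entries of $W$ are inverse gamma variables, so $\|\log W\|$ has a finite exponential moment. Induction in~\eqref{eq:polymer} gives
\begin{equation}\label{eq:crude}
\|\log Z(v)\|\leq\max_\pi\sum_{u\in\pi}\big(\log2+\|\log W_u\|\big),
\end{equation}
where $\pi$ ranges over the up-right paths from $(1,1)$ to $v$.

\subsubsection*{The lattice}
Let $\be_1,\be_2$ be the unit vectors of $\Z^2$ and $\one:=(1,1)$. We write $u\to v$ when $v-u\in\{\be_1,\be_2\}$. The $k$-th \emph{diagonal} is $\{(i,j):i-j=k\}$.

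\section{Matrix Whittaker arrays}\label{sec:arrays}

In this section we build an array of matrices as a function of the weights $W$. It contains the bottom edge of~\cite{ABO23} and extends it to times $n<N$.

\subsection{Local moves}

Let $x=(x_v)$ be an array of elements of $\pos_d$ indexed by a Young diagram in $\Z_{\geq1}^2$. Define
\[
H(x):=\tr[x_\one^{-1}]+\sum_{u\to v}\tr[x_ux_v^{-1}],\qquad D_k(x):=\prod_{i-j=k}|x_{(i,j)}|,
\]
where all sites belong to the diagram. We use the same notation in every dimension. For a site $v$, put
\[
A_v:=\sum_{u\to v}x_u,\qquad C_v:=\sum_{v\to w}x_w^{-1},
\]
except that $A_\one:=I_d$. The part of $H$ that involves $x_v$ is $\tr[A_vx_v^{-1}]+\tr[C_vx_v]$.

If $C_v\neq0$, let $G$ be the unique solution in $\pos_d$ of $GC_vG=A_v$. The \emph{local move} at $v$ replaces $x_v$ by $x_v^*:=Gx_v^{-1}G$. It is an involution, it preserves $\mu_d$, and it exchanges the two traces above. Hence it preserves $H$. Moreover,
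\begin{equation}\label{eq:move}
|x_v^*|=\frac{|A_v|}{|C_v|\,|x_v|},\qquad\qquad
\frac{|A_{v+\one}|}{|C_v|}=|x_{v+\be_1}|\,|x_{v+\be_2}|.
\end{equation}
The second identity is~\eqref{eq:detsum}, and holds when $v+\be_1$ and $v+\be_2$ belong to the diagram.

\subsection{The array and the bottom edge}

Let $R:=\{1,\dots,m\}\times\{1,\dots,N\}$. Starting from the empty array, insert the sites of $R$ in lexicographic order. To insert $v=(i,j)$, apply the local moves at the pairwise non-adjacent sites $v-p\one$, $1\leq p<i\wedge j$, and set $x_v:=A_v^{1/2}W_vA_v^{1/2}$. Define exponents
\[
\gamma_{i-N}:=\alpha_i-\alpha_{i+1}\ \ (i<m),\qquad
\gamma_{m-N}:=\alpha_m+\beta_N,\qquad
\gamma_{m-j}:=\beta_j-\beta_{j+1}\ \ (j<N).
\]

\begin{proposition}\label{prop:rsk}
The resulting array $x\in\pos_d^R$ satisfies $H(x)=\sum_{v\in R}\tr[W_v^{-1}]$, and $x_{(i,j)}=Z(i,j)$ whenever $i=m$ or $j=N$. Its law is
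\begin{equation}\label{eq:law}
M^d_{\alpha,\beta}(\diff x):=\frac{\e^{-H(x)}\prod_kD_k(x)^{-\gamma_k}}{\prod_{(i,j)\in R}\Gamma_d(\alpha_i+\beta_j)}\prod_{v\in R}\mu_d(\diff x_v).
\end{equation}
\end{proposition}

\begin{proof}
Each insertion is a bijection from (old array, $W_v$) to the new array. It preserves the product of the measures $\mu_d$ and increases $H$ by $\tr[A_vx_v^{-1}]=\tr[W_v^{-1}]$.

We claim that, after each insertion, the last site $v=(i,j)$ of every diagonal satisfies
\begin{equation}\label{eq:type}
x_v=Z(v),\qquad D_{i-j}(x)=\prod_{i'\leq i,\ j'\leq j}|W_{(i',j')}|.
\end{equation}
Inserting $v$ alters only the diagonal $k=i-j$. Just before the insertion, those of the sites $v-\be_1$, $v-\be_2$, $v-\one$ that lie in the quadrant are last on their diagonals. The first identity thus follows from~\eqref{eq:polymer} by induction. Multiplying~\eqref{eq:move} along the diagonal shows that the new value of $D_k$ is $|W_v|D_{k-1}D_{k+1}/D_k$, which gives the second.

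By~\eqref{eq:type}, the final array satisfies $\prod_j|W_{(i,j)}|=D_{i-N}/D_{i-N-1}$ and $\prod_i|W_{(i,j)}|=D_{m-j}/D_{m-j+1}$. Substituting in the joint density of the weights yields~\eqref{eq:law}.
\end{proof}

For $n\leq m$ and $j\leq n\wedge N$, set
\begin{equation}\label{eq:Y}
Y_j(n):=x_{(n+1-j,\,N+1-j)}.
\end{equation}
This does not depend on $m\geq n$, since later insertions do not touch the diagonal $n-N$. We have $Y_1(n)=Z(n,N)$. In this notation the edges are $Y_j(n-1)\to Y_j(n)$ and $Y_{j+1}(n)\to Y_j(n-1)$.

\begin{corollary}\label{coro:bottom}
The process $(Y(n))_{n\geq N}$ has the law of the bottom edge of~\cite[\S~4.3]{ABO23} under the singular initial state. In particular, $Y(n)$ is distributed according to the matrix Whittaker measure with parameters $(\alpha_1,\dots,\alpha_n)$ and $(\beta_1,\dots,\beta_N)$.
\end{corollary}

\begin{proof}
Take $m\geq N$ and integrate~\eqref{eq:law} over the diagonals $k<0$ and $k>m-N$. These two triangles give, by definition, the Whittaker functions $\psi^N$ of~\cite[\S~2]{ABO23}. The factors joining consecutive remaining diagonals are the kernels $P^N$ defined there. Thus $(Y(N),\dots,Y(m))$ has density proportional to
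\[
\e^{-\tr[Y_N(N)^{-1}]}\,\psi^N_{(\alpha_1,\dots,\alpha_N)}(Y(N))\prod_{n=N+1}^mP^N_{\alpha_n}\big(Y(n-1);Y(n)\big)\ \psi^N_\beta(Y(m)).
\]
This is the matrix Whittaker measure at time $N$, followed by the Doob transforms of the $P^N_{\alpha_n}$ by $\psi^N_\beta$. Those transforms are the transition kernels of the bottom edge.
\end{proof}

For $d=1$ the construction is the geometric RSK correspondence~\cite{OSZ14}. Then $Y_1(n)\cdots Y_k(n)$ is the partition function of $k$ disjoint paths, and $(\log Y_k(n))_{k,n}$ is the \emph{log-gamma line ensemble}.

\section{Planar duality and decoupling}\label{sec:duality}

From now on $d\geq2$ and $q:=d-1$. In this section we separate the first coordinate of $\R^d$ from the other $q$. The variables that link them form a Gaussian field on $R$. Passing to the dual field gives a model of the same form in which the linked region has one row and one column fewer. We repeat this until the region is empty.

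\subsection{Two systems of coordinates}

For $a>0$, $B\in\pos_q$ and $l,t\in\R^q$, let
\[
\Lo(a,B,l):=\begin{pmatrix}a&al^\top\\ al&B+all^\top\end{pmatrix},\qquad
\Up(a,B,t):=\begin{pmatrix}a+B[t]&t^\top B\\ Bt&B\end{pmatrix}.
\]
These are the two block Cholesky decompositions. Both are bijections onto $\pos_d$, both matrices have determinant $a|B|$, and $\Lo(a,B,l)^{-1}=\Up(a^{-1},B^{-1},-l)$. The Jacobians are $a^q$ and $|B|$, so that
\begin{equation}\label{eq:jac}
\mu_d(\diff x)=\begin{cases}
a^{q/2}|B|^{-1/2}\,\mu_1(\diff a)\,\mu_q(\diff B)\,\diff l&\text{if }x=\Lo(a,B,l),\\
a^{-q/2}|B|^{1/2}\,\mu_1(\diff a)\,\mu_q(\diff B)\,\diff t&\text{if }x=\Up(a,B,t).
\end{cases}
\end{equation}
Block multiplication gives
\begin{align}
\tr[\Lo(a_1,B_1,l_1)\Lo(a_2,B_2,l_2)^{-1}]&=\frac{a_1}{a_2}+\tr[B_1B_2^{-1}]+a_1B_2^{-1}[l_2-l_1],\label{eq:trL}\\
\tr[\Up(a_1,B_1,t_1)\Up(a_2,B_2,t_2)^{-1}]&=\frac{a_1}{a_2}+\tr[B_1B_2^{-1}]+a_2^{-1}B_1[t_2-t_1].\label{eq:trU}
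\end{align}
If $x=\Up(a,B,t)=\Lo(\tilde a,\tilde B,\tilde l)$, then comparing diagonal blocks of $x$ and of $x^{-1}$ gives
\begin{equation}\label{eq:switch}
\tilde a=a+B[t],\qquad \tilde B^{-1}=B^{-1}+a^{-1}tt^\top,\qquad a^{-1}=\tilde a^{-1}+\tilde B^{-1}[\tilde l\,].
\end{equation}

\subsection{Dual Gaussian fields}

Let $R_s:=\{1,\dots,m-s\}\times\{1,\dots,N-s\}$ and $s_*:=m\wedge N$. We label each unit face of $R_s$ by its lower left corner, so that the set of faces is $R_{s+1}$. Given $a\in\pos_1^R$, $B\in\pos_q^R$ and $0\leq s<s_*$, define
\begin{align}
Q_s(l)&:=B_{(s+1)\one}^{-1}[l_\one]+\sum_{u\to v\text{ in }R_s}a_uB_{v+s\one}^{-1}[l_v-l_u],&&l\in(\R^q)^{R_s},\label{eq:Q}\\
Q_s^*(t)&:=\sum_{u\to v\text{ in }R_s}a_u^{-1}B_{v+s\one}[t_u-t_{v-\one}],&&t\in(\R^q)^{R_{s+1}},\label{eq:Qdual}
\end{align}
with $t:=0$ outside $R_{s+1}$. Here $u$ and $v-\one$ are the two faces on either side of the edge $u\to v$. We also set $Q_{s_*}:=0$.

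\begin{lemma}\label{lemma:gauss}
For $0\leq s<s_*$ there is a constant $c>0$, independent of $a$ and $B$, such that
\[
\prod_{v\in R_s}\frac{a_v^{q/2}}{|B_{v+s\one}|^{1/2}}\int\e^{-Q_s(l)}\diff l
=c\,a_{(m-s,N-s)}^{q/2}\prod_{v\in R_{s+1}}\frac{|B_{v+(s+1)\one}|^{1/2}}{a_v^{q/2}}\int\e^{-Q_s^*(t)}\diff t.
\]
\end{lemma}

\begin{proof}
Consider the Euclidean space of $\R^q$-valued functions on the edges of $R_s$. Let $K$ be the operator acting as $a_uB_{v+s\one}^{-1}$ on the edge $u\to v$, and let $V$ be the subspace of gradients.

Associate with $t$ the function equal to $t_u-t_{v-\one}$ on horizontal edges $u\to v$, and to its negative on vertical ones. This function is a sum of circulations around faces, so it lies in $V^\perp$. The map is injective, and by Euler's formula its image is all of $V^\perp$.

Jacobi's identity for complementary minors states that $\det K_V=\det K\cdot\det(K^{-1})_{V^\perp}$, where subscripts denote compressions. Using $l_\one$ and the gradient of $l$ as integration variables, we obtain
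\[
\int\e^{-Q_s(l)}\diff l=c\,|B_{(s+1)\one}|^{1/2}\prod_{u\to v\text{ in }R_s}a_u^{-q/2}|B_{v+s\one}|^{1/2}\int\e^{-Q_s^*(t)}\diff t.
\]
It remains to collect powers. Let $\mathrm{in}(v)$ and $\mathrm{out}(v)$ be the degrees of $v$ in $R_s$. The total power of $a_v$ is $\frac q2(1-\mathrm{out}(v))$. This is $-\frac q2$ on $R_{s+1}$, it is $\frac q2$ at $(m-s,N-s)$, and it vanishes elsewhere. The total power of $|B_{v+s\one}|$ is $0$ for $v=\one$ and $\frac12(\mathrm{in}(v)-1)$ otherwise. This is $\frac12$ on $R_{s+1}+\one$ and vanishes elsewhere.
\end{proof}

\subsection{The decoupling chain}

\begin{definition}\label{def:chain}
Let $x$ have law $M^d_{\alpha,\beta}$ and write $x_v=\Lo(a^0_v,B^0_v,l^0_v)$. For $0\leq s<s_*$, pass from stage $s$ to stage $s+1$ as follows.
\begin{enumerate}
\item[(i)] Given everything constructed so far, sample $t^s$ with density proportional to $\e^{-Q_s^*}$, where $Q_s^*$ is computed from $(a^s,B^s)$.
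\item[(ii)] For $v\in R_{s+1}$, define new variables by
\begin{equation}\label{eq:step}
\Lo\big(a^{s+1}_v,B^{s+1}_{v+(s+1)\one},l^{s+1}_v\big)=\Up\big(a^s_v,B^s_{v+(s+1)\one},t^s_v\big).
\end{equation}
All other entries of the arrays $a^s\in\pos_1^R$ and $B^s\in\pos_q^R$ are kept.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:decoupling}
For $0\leq s\leq s_*$, the density of $(a^s,B^s,l^s)$ with respect to $\mu_1^{\otimes R}\otimes\mu_q^{\otimes R}\otimes\diff l$ is proportional to
\begin{equation}\label{eq:stage}
w_s(a,B)\,\e^{-H(a)-H(B)-Q_s(l)}\prod_{v\in R_s}\frac{a_v^{q/2}}{|B_{v+s\one}|^{1/2}},
\end{equation}
where
\[
w_s(a,B):=\prod_k\big(D_k(a)D_k(B)\big)^{-\gamma_k}\prod_{p=0}^{s-1}a_{(m-p,N-p)}^{q/2}.
\]
In particular, $a^{s_*}$ and $B^{s_*}$ are independent, with laws $M^1_{\alpha-q/2,\,\beta}$ and $M^{d-1}_{\alpha,\beta}$.
\end{theorem}

\begin{proof}
For $s=0$, the claim is~\eqref{eq:law} rewritten by means of~\eqref{eq:jac} and~\eqref{eq:trL}. Assume it for some $s<s_*$. Write $S:=R_{s+1}$ and $\bar v:=v+(s+1)\one$. By Lemma~\ref{lemma:gauss}, the density of $(a^s,B^s,t^s)$ is proportional to
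\[
w_{s+1}(a,B)\,\e^{-H(a)-H(B)-Q_s^*(t)}\prod_{v\in S}a_v^{-q/2}|B_{\bar v}|^{1/2}.
\]
Let $(\tilde a,\tilde B,\tilde l)$ be the image of $(a,B,t)$ under~\eqref{eq:step}. By~\eqref{eq:jac}, this change of variables turns the last product into $\prod_{v\in S}\tilde a_v^{q/2}|\tilde B_{\bar v}|^{-1/2}$. It preserves $w_{s+1}$: indeed, $a_v|B_{\bar v}|$ is unchanged, $v$ and $\bar v$ lie on the same diagonal, and $(m-p,N-p)\notin S$ for $p\leq s$. It remains to check that
\begin{equation}\label{eq:energy}
H(a)+H(B)+Q_s^*(t)=H(\tilde a)+H(\tilde B)+Q_{s+1}(\tilde l),
\end{equation}
with $Q_{s+1}$ computed from $(\tilde a,\tilde B)$. This is trivial if $S$ is empty, so assume that it is not.

Indexing the terms of~\eqref{eq:Qdual} by pairs of adjacent faces, we have
\[
Q_s^*(t)=\sum a_v^{-1}B_{\bar u}[t_v-t_u],
\]
where the sum is over the edges $u\to v$ of $\Z^2$ with at least one end in $S$. We group each term with the terms $a_u/a_v$ of $H(a)$ and $\tr[B_{\bar u}B_{\bar v}^{-1}]$ of $H(B)$, whenever these are present.
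\begin{itemize}
\item If $u,v\in S$, both are present. By~\eqref{eq:trU} and~\eqref{eq:trL}, the three terms add up to
\[
\tilde a_u/\tilde a_v+\tr[\tilde B_{\bar u}\tilde B_{\bar v}^{-1}]+\tilde a_u\tilde B_{\bar v}^{-1}[\tilde l_v-\tilde l_u].
\]
\item If $u\in S$ and $v\notin S$, then $v\in R$ and $\bar v\notin R$. By~\eqref{eq:switch}, the sum is
\[
(a_u+B_{\bar u}[t_u])/a_v=\tilde a_u/\tilde a_v.
\]
\item If $u\notin S$ and $v\in S$, then $u\notin R$ and $\bar u\in R$. By~\eqref{eq:switch}, the sum is
\[
\tr\big[B_{\bar u}(B_{\bar v}^{-1}+a_v^{-1}t_vt_v^\top)\big]=\tr[\tilde B_{\bar u}\tilde B_{\bar v}^{-1}].
\]
\end{itemize}
The only other term on the left of~\eqref{eq:energy} that contains a modified variable is $a_\one^{-1}$. By~\eqref{eq:switch} it equals $\tilde a_\one^{-1}+\tilde B_{(s+2)\one}^{-1}[\tilde l_\one]$, which supplies the first term of $Q_{s+1}$. This proves~\eqref{eq:energy} and completes the induction.

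For $s=s_*$ the set $R_s$ is empty and the last product in $w_s$ is $D_{m-N}(a)^{q/2}$. Replacing every $\alpha_i$ by $\alpha_i-q/2$ lowers $\gamma_{m-N}$ by $q/2$ and fixes the other exponents. The final assertion follows.
\end{proof}

Applying the theorem again to $B^{s_*}$, and so on, turns $M^d_{\alpha,\beta}$ into $d$ independent scalar arrays with laws $M^1_{\alpha-p/2,\,\beta}$, $0\leq p\leq d-1$.

\section{Edge asymptotics}\label{sec:edge}

In this section we show that the scalar array of Theorem~\ref{thm:decoupling} accounts for all the eigenvalues near the edge. Roughly speaking, each step of the chain removes the largest remaining eigenvalue and shifts the others by one place.

\subsection{Convergence to the Airy line ensemble}

For the rest of the article, take $\alpha_i=\theta>\frac{d-1}{2}$ and $\beta_j=0$, fix $r>0$, and let $m:=\lceil(r+1)N\rceil$. Put $\vartheta:=\theta-\frac{d-1}2$. Let $\zeta\in(0,\vartheta)$ be the unique solution of $r\Psi'(\zeta)=\Psi'(\vartheta-\zeta)$, and set
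\begin{equation}\label{eq:constants}
f(r):=-r\Psi(\zeta)-\Psi(\vartheta-\zeta),\qquad
\sigma^3:=-\frac{r\Psi''(\zeta)+\Psi''(\vartheta-\zeta)}2,\qquad
\kappa:=\frac{2\sigma^2}{\Psi'(\zeta)}.
\end{equation}
Define
\[
\Lambda_{(j-1)d+p}(n):=\log\lambda_p(Y_j(n))\quad(1\leq p\leq d),\qquad
\xi_k(n):=\log a^{s_*}_{(n+1-k,\,N+1-k)},
\]
and interpolate linearly in $n$. By Theorem~\ref{thm:decoupling}, $\xi$ is a log-gamma line ensemble with parameter $\vartheta$.

Let $\mathcal I_T:=\{n\in\Z:|n-rN|\leq TN^{2/3}\}$. For random functions $F,G$ of $n$, we write $F\approx G$ if, for every $T>0$,
\[
N^{-1/3}\max_{n\in\mathcal I_T}|F(n)-G(n)|\longrightarrow0\qquad\text{in probability as }N\to\infty.
\]
Let $\Ai=(\Ai_k)_{k\geq1}$ be the stationary Airy line ensemble~\cite{CH14}.

\begin{theorem}\label{thm:main}
For every $k\geq1$ we have $\Lambda_k\approx\xi_k$. Consequently, as $N\to\infty$,
\begin{equation}\label{eq:airy}
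\frac{\Lambda_k(rN+\kappa\tau N^{2/3})-Nf(r)+\Psi(\zeta)\kappa\tau N^{2/3}}{\sigma N^{1/3}}\ \Longrightarrow\ \Ai_k(\tau)-\tau^2
\end{equation}
in law, for the topology of uniform convergence on compact sets of $(k,\tau)\in\Z_{\geq1}\times\R$.
\end{theorem}

The second assertion follows from the first and Proposition~\ref{prop:scalar}. We prove the first in \S~\ref{subsec:proof}, after some preparation.

Call a family of events \emph{negligible} if their probabilities are $O(N^{-D})$ for every $D$, uniformly over the family. As is customary in random matrix theory, we write $X\prec b$ if $\{X>N^\eta b\}$ is negligible for every $\eta>0$, and $X=\Op$ if $|X|\prec1$. Such bounds will be uniform over $cN\leq n\leq m$, for any fixed $c>0$ and fixed indices $j,k,s$. By a union bound, $F-G=\Op$ implies $F\approx G$.

By Proposition~\ref{prop:rsk}, $H(x)$ is a gamma variable of shape $d\theta mN$. Thus $\Omega:=\{H(x)\leq N^3\}$ has negligible complement. On $\Omega$,
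\begin{equation}\label{eq:order}
x_\one\geq N^{-3}I_d,\qquad x_u\leq N^3x_v\quad\text{whenever }u\to v.
\end{equation}
The next result complements these one-sided bounds. Its proof, given in \S~\ref{sec:regularity}, does not use the chain.

\begin{proposition}\label{prop:regularity}
For every $k\geq1$ we have $\Lambda_k(n)-\Lambda_k(n-1)=\Op$.
\end{proposition}

\subsection{Eigenvalues along the chain}

\begin{lemma}\label{lemma:linear}
Let $y=\Up(a,B,t)=\Lo(\tilde a,\tilde B,\tilde l)$. Put $g:=\log(\lambda_1(y)/\tilde a)$ and $g':=\log(a/\lambda_d(y))$.
\begin{enumerate}
\item[(i)] The list $(\tilde a,\lambda_1(\tilde B),\dots,\lambda_q(\tilde B))$ agrees with $(\lambda_1(y),\dots,\lambda_d(y))$ term by term, up to factors in $[\e^{-g},\e^g]$. Each initial partial product of the first list is at most the corresponding product of the second.
\item[(ii)] The list $(\lambda_1(B),\dots,\lambda_q(B),a)$ agrees with $(\lambda_1(y),\dots,\lambda_d(y))$ term by term, up to factors in $[\e^{-g'},\e^{g'}]$.
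\item[(iii)] If $\nu$ and $\tilde\nu$ are unit eigenvectors for $\lambda_1(B)$ and $\lambda_q(\tilde B)$, then
\[
1\leq\e^g\leq1+\langle t,\nu\rangle^{-2},\qquad 1\leq\e^{g'}\leq1+\langle\tilde l,\tilde\nu\rangle^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\tilde B^{-1}$ is a principal submatrix of $y^{-1}$. By Cauchy interlacing, the ratios $\lambda_p(\tilde B)/\lambda_{p+1}(y)$ are at least $1$. Their product is $\e^g$, since $|y|=\tilde a|\tilde B|$. This proves (i).

The norm of a positive definite block matrix is at most the sum of the norms of its diagonal blocks. Hence $\tilde a\leq\lambda_1(y)\leq\tilde a+\|B\|$, while $\tilde a\geq B[t]\geq\|B\|\langle t,\nu\rangle^2$. This gives the first half of (iii). The remaining claims are the same statements for $y^{-1}=\Up(\tilde a^{-1},\tilde B^{-1},-\tilde l)=\Lo(a^{-1},B^{-1},-t)$.
\end{proof}

We now define the analogue of~\eqref{eq:Y} at stage $s$. For the site $v=v^s_j(n):=(n+1-s-j,\,N+1-s-j)$ of $R_s$, put
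\[
a^s_j(n):=a^s_v,\qquad B^s_j(n):=B^s_{v+s\one},\qquad Y^s_j(n):=\Lo\big(a^s_j(n),B^s_j(n),l^s_v\big).
\]
Then $Y^0=Y$, and~\eqref{eq:step} becomes
\begin{equation}\label{eq:shift}
Y^{s+1}_j(n)=\Up\big(a^s_{j+1}(n),B^s_j(n),t^s_v\big),\qquad v=v^{s+1}_j(n).
\end{equation}
Define $\Lambda^s_k(n)$ from $Y^s$ as $\Lambda_k(n)$ was defined from $Y$. Let $\widehat\Lambda^s_k(n)$ be the logarithm of the $k$-th term in the concatenation, over $j=1,2,\dots$, of the lists
\[
\big(a^s_j(n),\lambda_1(B^s_j(n)),\dots,\lambda_q(B^s_j(n))\big).
\]
Since $v^s_1(n)\notin R_{s+1}$, the entry $a^s_1(n)$ is not modified after stage $s$. Therefore
\begin{equation}\label{eq:top}
\widehat\Lambda^s_1=\xi_{s+1}.
\end{equation}
Finally, let $g^s_j(n):=\log\big(\lambda_1(Y^s_j(n))/a^s_j(n)\big)$. Lemma~\ref{lemma:linear}(i) gives
\begin{equation}\label{eq:defect}
|\Lambda^s_k-\widehat\Lambda^s_k|\leq g^s_{\lceil k/d\rceil},\qquad\qquad
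\sum_{k\leq K}\Lambda^s_k\geq\sum_{k\leq K}\widehat\Lambda^s_k\quad\text{for all }K.
\end{equation}

\begin{lemma}\label{lemma:shift}
For fixed $j,k\geq1$ and $s\geq0$, we have
\[
g^0_j(n)=\Op,\qquad\qquad \Lambda^{s+1}_k(n)=\widehat\Lambda^s_{k+1}(n)+\Op.
\]
\end{lemma}

\begin{proof}
The law~\eqref{eq:law} is invariant under simultaneous orthogonal conjugation. Given the eigenvalues $\lambda_p$ of $Y_j(n)$, its $(1,1)$ entry $a^0_j(n)$ is thus distributed as $\sum_p\lambda_pu_p^2\geq\lambda_1u_1^2$, with $u$ uniform on the unit sphere. The first claim follows.

For the second, let $v=v^{s+1}_j(n)$ and let $\tilde\nu$ be a unit eigenvector for the smallest eigenvalue of $B^{s+1}_j(n)$, chosen measurably. By~\eqref{eq:shift} and Lemma~\ref{lemma:linear}(ii)--(iii), it suffices to show that $-\log|\langle l^{s+1}_v,\tilde\nu\rangle|\prec1$.

Condition on $(a^{s+1},B^{s+1})$. By~\eqref{eq:stage} and~\eqref{eq:Q}, the field $l^{s+1}$ is centred Gaussian. Its value at $\one$ is independent of its gradient and has covariance $\frac12B^{s+1}_{(s+2)\one}$. Hence $\langle l^{s+1}_v,\tilde\nu\rangle$ is Gaussian with variance at least $\frac12\lambda_q(B^{s+1}_{(s+2)\one})$.

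The entry $B^{s+1}_{(s+2)\one}$ is not modified at later stages, so it is an entry of $B^{s_*}$. That array has law $M^q_{\alpha,\beta}$, so it too satisfies~\eqref{eq:order} outside a negligible event. The variance is then at least $\frac12N^{-3(2s+3)}$. The claim follows by bounding the Gaussian density.
\end{proof}

These estimates give only a one-sided comparison of $\Lambda$ with $\xi$. That is enough to show that, at some times, the first few matrices $Y_j(n)$ have all their eigenvalues close together on the logarithmic scale.

\begin{lemma}\label{lemma:pinch}
For all $K\geq1$ and $T,\varepsilon>0$ there is $T'>T$ such that the following holds with probability at least $1-\varepsilon$ for large $N$. There exist $n_-,n_+\in\mathcal I_{T'}$ with $\mathcal I_T\subset[n_-,n_+]$ and
\[
\max_{k,k'\leq K}|\Lambda_k(n_\pm)-\Lambda_{k'}(n_\pm)|\leq\varepsilon N^{1/3}.
\]
\end{lemma}

\begin{proof}
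By~\eqref{eq:top}, \eqref{eq:defect} and Lemma~\ref{lemma:shift},
\[
\sum_{k\leq K}\Lambda^s_k\geq\xi_{s+1}+\sum_{k\leq K-1}\Lambda^{s+1}_k+\Op.
\]
Iterating, we get $\sum_{k\leq K}\Lambda_k\geq\sum_{k\leq K}\xi_k+\Op$. On the other hand, \eqref{eq:order} gives $Y_{j+1}(n)\leq N^3Y_j(n-1)\leq N^6Y_j(n)$ on $\Omega$. Together with $\Lambda_1=\xi_1+g^0_1$, this shows that $\Lambda_k\leq\xi_1+\Op$ for each $k$. Combining the two bounds,
\begin{equation}\label{eq:squeeze}
\max_{k\leq K}|\xi_1-\Lambda_k|\leq\sum_{k\leq K}(\xi_1-\xi_k)+\Op.
\end{equation}
By Proposition~\ref{prop:scalar}, the sum on the right, after rescaling, converges in law to $\sum_{k\leq K}(\Ai_1-\Ai_k)$, locally uniformly. By Lemma~\ref{lemma:ergodic}, the infimum of this limit over any half-line is almost surely zero. So, for $T'$ and then $N$ large enough, the sum in~\eqref{eq:squeeze} falls below $\frac\varepsilon4N^{1/3}$ on each of the two components of $\mathcal I_{T'}\setminus\mathcal I_T$, with probability at least $1-\varepsilon/2$. The lemma follows.
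\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof}

We show by induction on $s\geq0$ that
\begin{equation}\label{eq:induction}
\Lambda^s_k\approx\widehat\Lambda^s_k\approx\Lambda_{k+s}\qquad\text{for all }k\geq1.
\end{equation}
By~\eqref{eq:top}, the case $k=1$ is the desired relation $\xi_{s+1}\approx\Lambda_{s+1}$.

For $s=0$, \eqref{eq:induction} follows from~\eqref{eq:defect} and Lemma~\ref{lemma:shift}. Assume it for some $s$. Lemma~\ref{lemma:shift} gives $\Lambda^{s+1}_k\approx\widehat\Lambda^s_{k+1}\approx\Lambda_{k+s+1}$. In view of~\eqref{eq:defect}, it remains to prove that $g^{s+1}_j\approx0$ for each $j$. We do so by bounding the variance of the dual field $t^s$ from below.

Fix $j$, $T$ and $\varepsilon>0$. For $n_-\leq n_+$, consider the strip of faces
\[
\mathcal F:=\{v^{s+1}_j(n):n_-\leq n\leq n_+\}
\]
of $R_s$. The face $v^{s+1}_j(n)$ has lower corners $v^s_{j+1}(n)$, $v^s_{j+1}(n+1)$ and upper corners $v^s_j(n-1)$, $v^s_j(n)$. Let $\varphi$ be a field equal to a fixed unit vector on $\mathcal F$ and to zero elsewhere. Only the edges on the boundary of the strip contribute to~\eqref{eq:Qdual}, so $Q^*_s(\varphi)\leq\varrho(n_-,n_+)$, where
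\begin{equation}\label{eq:resistance}
\begin{split}
\varrho(n_-,n_+):={}&\sum_{n=n_-}^{n_+}\left(\frac{\|B^s_j(n)\|}{a^s_j(n-1)}+\frac{\|B^s_{j+1}(n+1)\|}{a^s_{j+1}(n)}\right)\\
&+\frac{\|B^s_j(n_--1)\|}{a^s_{j+1}(n_-)}+\frac{\|B^s_j(n_+)\|}{a^s_{j+1}(n_++1)}.
\end{split}
\end{equation}

Put $k_i:=(i-1)d+s+1$, and take $T'$ from Lemma~\ref{lemma:pinch} with $K=k_{j+1}$. We have $\|B^s_i(n)\|\leq\lambda_1(Y^s_i(n))$, and~\eqref{eq:induction} gives
\[
\log\lambda_1(Y^s_i)\approx\log a^s_i\approx\Lambda_{k_i},\qquad i=j,\,j+1.
\]
Now apply Proposition~\ref{prop:regularity}. Uniformly over $n_\pm\in\mathcal I_{T'}$ and with errors understood in probability, each of the $O(N^{2/3})$ terms in the first line of~\eqref{eq:resistance} is at most $\e^{o(N^{1/3})}$. The two terms in the second line are at most
\[
\exp\big(\Lambda_{k_j}(n_\pm)-\Lambda_{k_{j+1}}(n_\pm)+o(N^{1/3})\big).
\]
Let $E$ be the event that $\varrho(n_-,n_+)\leq\e^{2\varepsilon N^{1/3}}$ for some $n_\pm\in\mathcal I_{T'}$ with $\mathcal I_T\subset[n_-,n_+]$. By Lemma~\ref{lemma:pinch}, $\P(E)\geq1-2\varepsilon$ for large $N$. Note that $E$ is determined by $(a^s,B^s)$.

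Condition on $(a^s,B^s)$ and suppose that $E$ occurs. For $n\in\mathcal I_T$, let $v=v^{s+1}_j(n)$ and let $\nu$ be a unit eigenvector for $\lambda_1(B^s_j(n))$. Take $\varphi$ equal to $\nu$ on the strip provided by $E$. Since $t^s$ has density proportional to $\e^{-Q^*_s}$, the Cauchy--Schwarz inequality gives
\[
\operatorname{Var}\langle t^s_v,\nu\rangle\geq\frac{\langle\varphi_v,\nu\rangle^2}{2Q^*_s(\varphi)}\geq\frac12\e^{-2\varepsilon N^{1/3}}.
\]
Hence $|\langle t^s_v,\nu\rangle|\leq\e^{-2\varepsilon N^{1/3}}$ has conditional probability at most $2\e^{-\varepsilon N^{1/3}}$. We take a union bound over $n\in\mathcal I_T$ and apply Lemma~\ref{lemma:linear}(iii) to~\eqref{eq:shift}. For large $N$, with probability at least $1-3\varepsilon$,
\[
0\leq\max_{n\in\mathcal I_T}g^{s+1}_j(n)\leq\log\big(1+\e^{4\varepsilon N^{1/3}}\big).
\]
Since $\varepsilon$ and $T$ are arbitrary, $g^{s+1}_j\approx0$. This completes the induction and the proof.\qed

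\subsection{The partition function}

\begin{corollary}\label{coro:polymer}
Let $Z_N:=Z(\lfloor rN\rfloor,N)$. Then
\[
\left(\frac{\log\lambda_p(Z_N)-Nf(r)}{\sigma N^{1/3}}\right)_{1\leq p\leq d}\Longrightarrow\big(\Ai_1(0),\dots,\Ai_d(0)\big).
\]
In particular, $(\log|Z_N|-dNf(r))/(\sigma N^{1/3})$ converges in law to $\Ai_1(0)+\dots+\Ai_d(0)$. Moreover, $N^{-1}\log\lambda_p(Z_N)\to f(r)$ almost surely and in $L^1$, for every $p$.
\end{corollary}

\begin{proof}
Since $Z(n,N)=Y_1(n)$, the limits in law follow from Theorem~\ref{thm:main}. For the last claim, write $f=f(r)$ and let $z$ be the $(1,1)$ entry of $Z_N$. By~\eqref{eq:top}, $z$ is a log-gamma partition function with parameter $\vartheta$. By orthogonal invariance, all diagonal entries of $Z_N$ have the law of $z$. As $\lambda_1(Z_N)\leq\tr[Z_N]$, the first bound in~\eqref{eq:ldp} shows that $\P(\lambda_1(Z_N)>\e^{N(f+\varepsilon)})$ is summable for every $\varepsilon>0$.

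Let $E_N$ be the event that $\lambda_1(Z_N)\leq\e^{N(f+1)}$ and $\lambda_d(Z_N)\leq\e^{N(f-2\varepsilon)}$. Given the eigenvalues, $z$ is distributed as $\sum_p\lambda_pu_p^2$ with $u$ uniform on the sphere. The event $1-u_d^2\leq\e^{-N(1+2\varepsilon)}$ has probability at least $\e^{-CN}$ for some $C$. Therefore
\[
\P(E_N)\leq\e^{CN}\,\P\big(z\leq2\e^{N(f-2\varepsilon)}\big),
\]
which is summable by the second bound in~\eqref{eq:ldp}. The Borel--Cantelli lemma gives almost sure convergence. Uniform integrability follows from~\eqref{eq:crude}, by the exponential Chebyshev inequality and a union bound over paths.
\end{proof}

\section{Regularity of the bottom edge}\label{sec:regularity}

In this section we prove Proposition~\ref{prop:regularity}. Resampling one matrix splits a large increment into two large increments, and local moves carry one of them to any of order $N$ earlier times. The total increase along the line is too small for this to happen often.

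Throughout, we use that $\gamma_k=0$ for $k\neq m-N$ in the homogeneous case. For a site $v$ off that diagonal, the local move at $v$ therefore preserves~\eqref{eq:law}. Also, the conditional law of $x_v$ given the other entries is proportional to
\begin{equation}\label{eq:gig}
\e^{-\tr[Ay^{-1}]-\tr[Cy]}\mu_d(\diff y),\qquad A=A_v,\quad C=C_v.
\end{equation}

\subsection{A one-site estimate}

\begin{lemma}\label{lemma:split}
Let $A,C\in\pos_d$ with $\ell:=-\log|AC|>0$, and let $y$ have law proportional to~\eqref{eq:gig}. Put $\ell_-:=\log|A^{-1}y|$ and $\ell_+:=-\log|Cy|$, so that $\ell_-+\ell_+=\ell$. With $\rho:=1/(40d)$,
\[
\P\Big(\ell_-\wedge\ell_+\leq\rho\ell,\ \ \tr[Ay^{-1}]+\tr[Cy]\leq\e^{\rho\ell/d}\Big)\leq\frac12.
\]
\end{lemma}

\begin{proof}
The local move preserves~\eqref{eq:gig}, exchanges the two traces, and exchanges $\ell_-$ with $\ell_+$. It thus suffices to show that
\[
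E:=\{\ell_-\leq\rho\ell,\ \tr[Ay^{-1}]\leq\e^{\rho\ell/d}\}
\]
has probability at most $\frac14$. After a congruence, we may assume that $A=I_d$ and that $C=\operatorname{diag}(c_1,C')$ is diagonal with smallest entry $c_1$. Then $c_1\leq\e^{-\ell/d}$. For $y=\Lo(a,B,l)$,
\[
\tr[y^{-1}]=a^{-1}+\tr[B^{-1}]+B^{-1}[l],\qquad \tr[Cy]=c_1a+\tr[C'B]+aC'[l].
\]
Using~\eqref{eq:jac} and integrating over $l$, we find that $u:=\log a$ has density proportional to $\phi(u)\exp(-c_1\e^u)$, where
\[
\phi(u):=\exp(-\e^{-u})\int_{\pos_q}|\e^{-u}B^{-1}+C'|^{-1/2}\,|B|^{-1/2}\,\e^{-\tr[B^{-1}]-\tr[C'B]}\mu_q(\diff B).
\]
The function $\phi$ is nondecreasing. On $E$ we have $u\geq-\rho\ell$ and $\log|B|\geq-\rho\ell$, and hence $u=\ell_--\log|B|\leq2\rho\ell$. We compare the interval $[-\rho\ell,2\rho\ell]$ with $[2\rho\ell,\ell/d]$, on which $\exp(-c_1\e^u)\geq\e^{-1}$. This gives
\[
\P(E)\leq\frac{3\rho\ell\,\phi(2\rho\ell)}{\e^{-1}(\ell/d-2\rho\ell)\,\phi(2\rho\ell)}=\frac{3\e}{38}<\frac14.\qedhere
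\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:regularity}}

Let $\delta_j(n):=\log|Y_j(n)|-\log|Y_j(n-1)|$. On $\Omega$, the eigenvalues of $Y_j(n-1)^{-1}Y_j(n)$ are at least $N^{-3}$, so
\begin{equation}\label{eq:twosided}
\delta_j(n)\geq-3d\log N,\qquad N^{-3}Y_j(n-1)\leq Y_j(n)\leq N^{3d}\e^{\delta_j(n)}Y_j(n-1).
\end{equation}
It therefore suffices to prove that $\delta_J(n)\prec1$ for every $J$, uniformly over $cN\leq n\leq m$ for every $c>0$. We argue by induction on $J\geq1$, assuming the claim for all $j<J$.

Put $h(n):=\sum_{j\leq J}\log|Y_j(n)|$ and $\Delta(n):=h(n)-h(n-1)$. By the induction hypothesis, $\Delta(n)=\delta_J(n)+\Op$. Fix $\eta>0$ and $n\in[cN,m]$, and let $p(b):=\P(\Delta(n)\geq b)$. Below we take $b\geq N^\eta$ and $b':=\rho b/4$. We write $\epsilon_N$ for quantities that are $O(N^{-D})$ for every $D$, uniformly in $n$ and $b$.

\emph{Step 1: splitting an increment.} At the site of $y=Y_J(n-1)$ we have
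\[
A=Y_J(n-2)+Y_{J+1}(n),\qquad C=Y_J(n)^{-1}+Y_{J-1}(n-2)^{-1},
\]
where the last term is absent if $J=1$. In the notation of Lemma~\ref{lemma:split}, it follows that
\begin{equation}\label{eq:ellbounds}
\delta_J(n-1)\geq\ell_-,\qquad\delta_J(n)\geq\ell_+.
\end{equation}
If $J>1$, then~\eqref{eq:order}, \eqref{eq:twosided} and the induction hypothesis give, on $\Omega$,
\[
Y_J(n)\leq N^3Y_{J-1}(n-1)\leq\e^{\Op}Y_{J-1}(n-2).
\]
So in all cases $C\leq\e^{\Op}Y_J(n)^{-1}$, whence $\ell_+\geq\delta_J(n)+\Op$. Also $\ell_-\geq-3d\log N$ on $\Omega$. Thus $\ell\geq\Delta(n)+\Op$, and $\P(\ell\geq b/2)\geq p(b)-\epsilon_N$.

The variable $\ell$ depends only on the entries other than $y$. On $\Omega\cap\{\ell\geq b/2\}$, the trace condition in Lemma~\ref{lemma:split} holds for large $N$. Applying the lemma conditionally on those entries, we get
\[
\P(\ell_-\wedge\ell_+>\rho b/2)\geq\tfrac12\P(\ell\geq b/2)-\P(\Omega^{\mathsf c}).
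\]
By~\eqref{eq:ellbounds} and the first bound in~\eqref{eq:twosided}, this proves the case $k=1$ of
\begin{equation}\label{eq:two}
\P\big(\Delta(n)\geq b',\ \Delta(n-k)\geq b'\big)\geq\tfrac12p(b)-\epsilon_N.
\end{equation}

\emph{Step 2: moving an increment.} Let $J<i<m$, and apply the local moves at the pairwise non-adjacent sites of $Y_1(i),\dots,Y_J(i)$. This preserves the law of the array. Among the values of $h$, it changes only $h(i)$. Multiplying~\eqref{eq:move} over these sites gives the new value
\[
h^*(i)=h(i-1)+h(i+1)-h(i)+\log\frac{|Y_J(i-1)+Y_{J+1}(i+1)|}{|Y_J(i-1)|}.
\]
The last term is nonnegative, so the new increment satisfies $\Delta^*(i)\geq\Delta(i+1)$. For $i=n-k$ with $k\geq2$, the increment $\Delta(n)$ is unaffected. Hence the left side of~\eqref{eq:two} is nondecreasing in $k$. In particular, \eqref{eq:two} holds for all $1\leq k\leq L:=\lfloor cN/2\rfloor$.

\emph{Step 3: counting large increments.} On $\Omega$, every entry of the array satisfies
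\[
N^{-3(m+N)}I_d\leq x_v\leq N^{3(m+N)}Z(m,N).
\]
Together with~\eqref{eq:crude}, this gives $|h(i)|\prec N$, and so $\sum_{k=1}^L\Delta(n-k)\prec N$. Each summand is at least $-3dJ\log N$ on $\Omega$. Outside a negligible event, at most $N^{1+\eta/4}/b'$ of the summands are therefore as large as $b'$. Summing~\eqref{eq:two} over $k$ yields
\[
\tfrac12L\,p(b)\leq\frac{N^{1+\eta/4}}{b'}\,p(b')+\epsilon_N.
\]
For large $N$ and all $b\geq N^\eta$, we conclude that
\[
p(b)\leq N^{-\eta/2}\,p(\rho b/4)+\epsilon_N.
\]
Starting from $b=N^{2\eta}$, we may iterate this any fixed number of times once $N$ is large. Hence $\{\Delta(n)\geq N^{2\eta}\}$ is negligible. Since $\eta$ is arbitrary, $\Delta(n)\prec1$, and so $\delta_J(n)\prec1$.\qed

\appendix
\section{The log-gamma line ensemble}\label{app:scalar}

Here we state the scalar results used above. Let $\xi$ be the log-gamma line ensemble with parameter $\vartheta$ and $N$ rows, and recall the constants~\eqref{eq:constants}.

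\begin{proposition}\label{prop:scalar}
The convergence~\eqref{eq:airy} holds with $\xi_k$ in place of $\Lambda_k$.
\end{proposition}

For $r=1$ this is proved in~\cite[\S~25]{AH26}. The same deduction applies to every slope, and we include it for completeness.

\begin{proof}
By~\cite[Theorem~1.2]{BCD21}, if $n/N\to r$, then $(\xi_1(n)-Nf(n/N))/(\sigma N^{1/3})$ converges to the GUE Tracy--Widom law, which is the law of $\Ai_1(0)$. Differentiating~\eqref{eq:constants} gives $f'(r)=-\Psi(\zeta)$ and $f''(r)=-\Psi'(\zeta)^2/(2\sigma^3)$, so that $\kappa^2f''(r)/(2\sigma)=-1$. Hence, for each $\tau$, the rescaled top line converges in law to $\Ai_1(0)-\tau^2$.

By~\cite[Proposition~6.4]{BCD23}, $\xi$ has the Gibbs property with log-gamma steps and exponential interaction. For such ensembles, the main theorem of~\cite[\S~1.2.1]{DW21} states that one-point convergence of the top line to a fixed law, shifted by an inverted parabola, implies tightness of all the lines. It also states that every limit point has the Brownian Gibbs property. The diffusion coefficient is the variance of the step law tilted to have mean $f'(r)$, namely $\Psi'(\zeta)$. In our scaling it becomes $\kappa\Psi'(\zeta)/\sigma^2=2$.

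The main theorem of~\cite{AH26} applies to any such Brownian Gibbsian ensemble $\mathcal L$ for which the family $(\mathcal L_1(\tau)+\tau^2)_{\tau\in\R}$ is tight. It states that $\mathcal L_k(\tau)=\Ai_k(\tau)-\tau^2+c_1\tau+c_0$ in law, with $(c_0,c_1)$ independent of $\Ai$. Here $\mathcal L_1(\tau)+\tau^2$ has the law of $\Ai_1(\tau)$ for every $\tau$. Comparing characteristic functions near the origin gives $c_0=c_1=0$.
\end{proof}

\begin{lemma}\label{lemma:ergodic}
For every $K$, almost surely, the infimum of $\Ai_1-\Ai_K$ over every half-line is zero.
\end{lemma}

\begin{proof}
Resample the top $K$ lines on $[-1,1]$ by the Brownian Gibbs property~\cite{CH14}. This shows that $\P(\Ai_1(0)-\Ai_K(0)<\varepsilon)>0$ for every $\varepsilon>0$. The ensemble $\Ai$ is ergodic under shifts~\cite{CS14}, so the claim follows from the ergodic theorem.
\end{proof}

Finally, Georgiou and Sepp\"al\"ainen~\cite[\S~2]{GS13} proved a large deviation principle at speed $N$ for the log-gamma free energy. The rate function is positive above $f(r)$ and infinite below it. Thus, for $\log z=\xi_1(\lfloor rN\rfloor)$ and every $\varepsilon>0$,
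\begin{equation}\label{eq:ldp}
\begin{split}
\limsup_{N\to\infty}\frac1N\log\P\big(z\geq\e^{N(f(r)+\varepsilon)}\big)&<0,\\
\lim_{N\to\infty}\frac1N\log\P\big(z\leq\e^{N(f(r)-\varepsilon)}\big)&=-\infty.
\end{split}
\end{equation}
Their convention for the endpoints of the paths differs from ours by a bounded number of weights. This does not affect~\eqref{eq:ldp}, because the logarithm of a weight has an exponential upper tail and a superexponential lower tail.

\end{document}
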